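\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fG}{\mathsf{G}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\MHM}{\mathrm{MHM}}
\newcommand{\MHS}{\mathrm{MHS}}
\newcommand{\MTM}{\mathrm{MTM}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\gr}{\mathrm{gr}}
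\newcommand{\tgr}{\vec{\mathrm{gr}}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\SSu}{\mathrm{SS}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Supp}{Supp}

\title[Rigid complexes and Hodge modules]{Rigid constructible complexes, Hodge modules and equivalences of cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of Simpson says that a rigid irreducible local system underlies a variation of Hodge structure. We extend this theorem to the whole constructible derived category. In particular, on any complex quasi-projective variety, every constructible complex $K$ with $\Ext^1(K,K)=0$ underlies a complex of mixed Hodge modules.

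We apply this to integral transforms between smooth projective varieties. Every invertible constructible kernel lifts to mixed Hodge modules after a rank one twist, and the associated graded of the lift is a derived equivalence between the two cotangent bundles. Thus the relation that Cautis, Dodd and Kamnitzer found between the Radon transform on Grassmannians and the stratified Mukai flop holds for every such equivalence.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rigidity and mixed Hodge modules}
A constructible complex which lifts to Saito's category of mixed Hodge modules acquires a weight filtration and, through its Hodge filtration, a complex of coherent sheaves on the cotangent bundle. Such lifts are usually found by building the complex from a constant sheaf with the six operations. One would like to recognize them from intrinsic properties instead.

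For irreducible local systems there is such a criterion. Simpson \cite{Si2} proved that a rigid irreducible local system on a smooth projective variety underlies a complex variation of Hodge structure, and Mochizuki \cite{Mo2} treated the quasi-projective case. Budur and Wang \cite{BW} have conjectured that the link between rigidity and geometric origin persists beyond local systems.

Our first main result (Theorem \ref{thm:main}) is Simpson's theorem for arbitrary constructible complexes. As usual, rigidity is measured with determinants and local monodromies held fixed. The simplest case needs no auxiliary conditions (Corollary \ref{cor:ext}):
\begin{quote}
\emph{Every constructible complex $K$ with $\Ext^1(K,K)=0$ underlies a bounded complex of mixed Hodge modules with complex coefficients.}
\end{quote}
Here $K$ need not be perverse or semisimple, it may have negative self-extensions, and its simple constituents are not assumed to be rigid. If $\End(K)=\C$, the lift is unique up to a one-dimensional Hodge structure.

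\subsection{Equivalences and their associated graded}
Cautis, Dodd and Kamnitzer \cite{CDK} studied the kernel $j_*\O_U$, where $U$ is the open orbit in a product of two complementary Grassmannians. This kernel gives an equivalence of categories of $\D$-modules. Using a categorical $\mathfrak{sl}_2$ action, they showed that its Hodge associated graded gives an equivalence between the cotangent bundles. For full flag varieties, a $K$-theoretic form of this relation goes back to Tanisaki \cite{Ta}.

Our second main result (Theorem \ref{thm:equiv}) shows that invertibility alone accounts for this. Let $X$ and $Y$ be any smooth projective varieties and let $K$ be any invertible constructible kernel on $X\times Y$. After twisting by a rank one local system, which is unnecessary if $b_1(X)=0$, the kernel $K$ has an essentially unique lift to mixed Hodge modules. This lift induces equivalences
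$$D^b\MHM(X)\xrightarrow{\sim}D^b\MHM(Y)\quad\text{and}\quad D^b\Coh^{\C^\times}(T^*X)\xrightarrow{\sim}D^b\Coh^{\C^\times}(T^*Y),$$
which are intertwined by the associated graded functor. When $b_1(X)=0$, we obtain a canonical embedding of the group of invertible constructible kernels on $X$ into the group of invertible coherent kernels on $T^*X$ (Corollary \ref{cor:group}).

\subsection{The method and earlier work}
We write a complex $K$ as a twisted complex over the derived endomorphism algebra of its simple constituents, and we use rigidity twice. First we lift this algebra to mixed twistor structures. This lets us move all of $K$ along the twistor lines of its constituents, and rigidity forces the constituents to be variations of Hodge structure (section \ref{se:constituents}). The algebra then lifts to mixed Hodge structures, so their Tannakian group acts on it. Rigidity says that $K$ is fixed by this group, and we show that a fixed object is equivariant (sections \ref{se:torus} and \ref{se:unipotent}).

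The end of the first step is Simpson's argument. The second step follows the principle that rigid objects are equivariant, as in Polishchuk \cite{P}, Seidel--Solomon \cite{SS} and Seidel \cite{Se}. Enrichments of sheaf categories over Hodge structures appear in Drew's work on motivic Hodge modules and in \cite{Tu}. For local systems, related Hodge and twistor structures were constructed by Eyssidieux--Simpson \cite{ES} and Pridham \cite{Pr}. In section \ref{se:galois} we adapt Grothendieck's proof of the monodromy theorem. Lemma \ref{lem:ula} is an instance of the relation between dualizability and local acyclicity found by Lu and Zheng \cite{LZ}.

We rely on the theories of Saito and Mochizuki, and section \ref{sec:mhm} states what we take from them.

\subsection{Generalizations}
In view of Simpson's conjecture and \cite{BW}, one expects the constituents of a rigid complex to be of geometric origin. We do not prove this. We also do not treat holonomic kernels with irregular singularities.

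\section{Rigid constructible complexes}

\subsection{Notation}\label{se:notation}
All varieties are quasi-projective over $\C$, and $d_W=\dim W$. We work on a smooth variety $W$. This loses nothing, since a singular variety has a closed embedding in a smooth one. We write $D_c(W)$ for the bounded derived category of algebraically constructible sheaves of $\C$-vector spaces. Let $R=\C[[t]]$ and let $\kk$ be an algebraic closure of its fraction field. We write $D_c(W,R)$ for the analogous category with finitely generated $R$-modules as stalks.

By refining the perverse truncation filtration of $K\in D_c(W)$, we obtain maps $0=K_0\to K_1\to\dots\to K_m=K$ whose cones are
\begin{equation}\label{eq:cells}
\IC(U_j,L_j)[n_j],\qquad n_1\ge n_2\ge\dots\ge n_m.
\end{equation}
Here $U_j\subset W$ is smooth, connected and locally closed, and $L_j$ is an irreducible local system on it. We call the simple perverse sheaves $\IC(U_j,L_j)$ the \textbf{constituents} of $K$. Conversely, any iterated extension of the form \eqref{eq:cells} has exactly these constituents, since the ordering of the $n_j$ makes the connecting maps on perverse cohomology vanish.

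We fix a normal crossing compactification of each $U_j$. The local monodromies of $L_j$ are those around its boundary components.

\subsection{Deformations}
A \textbf{deformation} of $K$ is an object $\sK\in D_c(W,R)$ with an isomorphism $\sK\otimes^L_R\C\cong K$. It is \textbf{trivial} if $\sK\cong K\otimes R$. In that case the isomorphism can be chosen to reduce to the identity.

\begin{Definition}
\begin{enumerate}
\item $K$ is \textbf{normalized} if each $L_j$ has quasi-unipotent local monodromies and determinant of finite order.
\item A deformation $\sK$ is \textbf{equisingular} if the constituents of $\sK\otimes_R\kk$ are $\IC(U_j,L'_j)$ for $j=1,\dots,m$, where $L_j'$ and $L_j\otimes\kk$ have the same determinant and conjugate local monodromies.
\item $K$ is \textbf{rigid} if every equisingular deformation of $K$ is trivial.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:trivial}
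A deformation $\sK$ is trivial if $\Ext^1(K,K)=0$ or if $\sK\otimes_R\kk\cong K\otimes\kk$.
\end{Lemma}
\begin{proof}
The $R$-modules $N^i=\Ext^i(K\otimes R,\sK)$ are finitely generated, and there are exact sequences
$$0\to N^i/tN^i\to\Ext^i(K,K)\to\ker(t\,|\,N^{i+1})\to0.$$
In the first case $N^1=0$. In the second case $N^0$ has rank $\dim\End(K)$. Either way $N^0\to\End(K)$ is onto. A lift of the identity is an isomorphism by Nakayama's lemma.
\end{proof}

\begin{Remark}
Suppose that an irreducible local system $L$ on $U$ is rigid in the usual sense, that is, isolated among local systems with the same determinant and local monodromies. Then $\IC(U,L)$ is rigid by the second case of the lemma.
\end{Remark}

\subsection{Normalization}\label{se:galois}
In our applications, being normalized costs at most a rank one twist.

\begin{Proposition}\label{prop:galois}
Let $f:W\to A$ be a morphism of smooth projective varieties with $A$ connected. Let $K\in D_c(W)$ satisfy $f(\Supp K)=A$, and suppose that $f^*:H^1(A,\C)\to\Ext^1(K,K)$ is onto. Then $K\otimes f^*\chi$ is normalized for some $\chi$ in the torus
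$$\mathbb T=\Hom(H_1(A,\Z)/\mathrm{torsion},\C^\times).$$
\end{Proposition}
\begin{proof}
Choose a Whitney stratification adapted to $K$, and take the $U_j$ to be strata. Let $\sS$ be the set of isomorphism classes of complexes which are constructible for this stratification, have the same stalk Betti numbers as $K$, and satisfy the hypothesis on $\Ext^1$.

We first show that $\sS$ is a finite union of $\mathbb T$-orbits. Choose a finite triangulation refining the stratification, and let $\Lambda$ be the incidence algebra of its poset of simplices. Complexes constructible for the triangulation form the bounded derived category of $\Lambda$-modules \cite[Section 8.1]{KS1}. Since $\Lambda$ has finite global dimension, every member of $\sS$ is given by a differential on one of finitely many graded projective modules $\Pi$.

Twisting by $\mathbb T$ comes from an action which rescales the arrows of $\Lambda$. So $\Aut(\Pi)\rtimes\mathbb T$ acts on the scheme of differentials on $\Pi$, and all of this is defined over $\Q$. The tangent space to this scheme, modulo the tangent space to the $\Aut(\Pi)$-orbit, is $\Ext^1$. Hence members of $\sS$ have open orbits under $\Aut(\Pi)\rtimes\mathbb T$. There are finitely many open orbits and each has a $\overline\Q$-point. This proves the finiteness, and after a twist we may assume that $K$ is defined over $\overline\Q$.

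For a large prime $\ell$ and an isomorphism $\C\cong\overline\Q_\ell$, each $L_j$ now preserves a lattice and so is \'etale. \'Etale $\overline\Q_\ell$-complexes form a full triangulated subcategory of $D_c(W)$ \cite[6.1.2]{BBD}. Therefore $K$ is \'etale.

Let $k\subset\C$ be a finitely generated field over which $f$, the strata, their compactifications and all boundary components are defined. Choose $\sigma\in\Aut(\C/k)$ inducing on $\overline k$ a Frobenius element at a closed point of good reduction, with residue field $\mathbb F_q$ and $\ell\nmid q$. By the Weil conjectures, no eigenvalue of $\sigma$ on $H^1(A,\Q_\ell)$ or on any $H^1(U_j,\Q_\ell)$ is a root of unity. We will freely replace $\sigma$ by a power.

All the conjugates $\sigma^aK$ lie in $\sS$, so two of them differ by some $\chi\in\mathbb T$. Some constituent has support dominating $A$, and the fundamental group of its stratum has image of finite index in $\pi_1(A)$. Comparing determinants on that stratum shows that $\chi$ takes values in $\ell$-adic units. So $\chi$ is \'etale, and we may assume that $\sigma K\cong K\otimes f^*\chi$.

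Write $\chi=\chi_0\chi_1$, where $\chi_0$ has finite order and $\chi_1$ takes values in the group of principal units of $\overline\Z_\ell$. This group is a divisible $\Z_\ell$-module, and $\sigma-1$ is injective on $H_1(A,\Z_\ell)/\mathrm{torsion}$. Hence $\chi_1=\psi\cdot\sigma(\psi)^{-1}$ for some \'etale $\psi\in\mathbb T$. Replace $K$ by $K\otimes f^*\psi$. All its $\sigma$-conjugates are now twists of it by characters of bounded order, so there are finitely many. Thus we may assume that $\sigma$ fixes $K$ and each $L_j$.

The $\ell$-adic logarithm of $\det L_j$ is a $\sigma$-invariant class in $H^1(U_j,\overline\Q_\ell)$, so it vanishes. Also $\sigma$ acts on inertia through the cyclotomic character. The finite set of logarithms of eigenvalues of a local monodromy of $L_j$ is therefore stable under multiplication by $q$, so it is $\{0\}$. Since the units with logarithm zero are the roots of unity, $K$ is normalized.
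\end{proof}

\section{Mixed Hodge modules and mixed twistor modules}\label{sec:mhm}

\subsection{Mixed Hodge modules}\label{se:hodge}
We write $\MHM(W)$ for the category of Saito's real algebraic mixed Hodge modules \cite{Sa1,Sa2} equipped with an action of $\C$; see \cite[Appendix A]{DV}. It is a $\C$-linear abelian category of finite length, with the six operations on its bounded derived category. The underlying filtered $\D$-module of an object is the summand on which the two actions of $\C$ agree. We use two further facts.

First, let $L$ be a polarizable complex variation of Hodge structure on $U$ with quasi-unipotent local monodromies. Then $\IC(U,L)$ underlies a pure object of $\MHM(W)$, by \cite[Theorem 3.21]{Sa2} applied to $L\oplus\overline L$. Twisting by a one-dimensional Hodge structure, we can make its weight zero.

Second, we need Deligne's description of $\MHS=\MHM(\pt)$.

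\begin{Theorem}[\cite{De}]\label{thm:deligne}
$\MHS$ is the tensor category of finite-dimensional representations of a group $G=G_u\rtimes T$. Here $T=(\C^\times)^2$, and $G_u$ is pro-unipotent with Lie algebra freely generated by elements $z_{p,q}$ of bidegree $(-p,-q)$, for $p,q\ge1$.
\end{Theorem}

Thus an ind-object of $\MHS$ is a bigraded vector space with operators $z_{p,q}$, subject to no relations, such that each vector is killed by all but finitely many words in these operators. A vector of bidegree $(a,b)$ has weight $a+b$.

\subsection{Harmonic bundles and mixed twistor modules}\label{se:twistor}
An irreducible local system $L$ on a smooth variety $U$ has a tame, purely imaginary pluri-harmonic metric, unique up to a scalar \cite{JZ,Mo1}. Purely imaginary refers to the eigenvalues of the residues of the Higgs field $\theta$. The flat connection is $\nabla^u+\theta+\theta^\dagger$ with $\nabla^u$ unitary, and
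$$\nabla_\lambda=\nabla^u+\lambda^{-1}\theta+\lambda\theta^\dagger,\qquad\lambda\in\C^\times,$$
is a holomorphic family of flat connections. Setting $\lambda=1+t$ gives a local system $L_R$ of free $R$-modules deforming $L$.

Let $\MTM(W)$ be Mochizuki's category of algebraic mixed twistor $\D$-modules with purely imaginary KMS spectrum \cite[Chapter 14]{Mo3}. It is a $\C$-linear abelian category of finite length, and $\MTM(\pt)$ is the Tannakian category of mixed twistor structures. An object has an underlying family of $\D$-modules, flat over the $\lambda$-line. Its fibre at $\lambda=1$ is the underlying holonomic $\D$-module. By \cite{Mo1}, the regular holonomic module of $\IC(U,L)$ underlies a pure object whose family over $U$ is $\nabla_\lambda$.

Now let $\sA$ be either $\MHM$ or $\MTM$. The functor from $\sA(W)$ to $\D$-modules is exact and faithful. For $M\in\sA(W)$, let $\rho M$ be the analytic de Rham complex of the underlying $\D$-module. We regard $\rho$ as an exact functor to complexes of sheaves and extend it to complexes of ind-objects. On a point it is a fibre functor, which we call $\omega$, and $\rho(V\boxtimes M)=\omega V\otimes\rho M$.

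The following is part of the six operations and their compatibility with those for $\D$-modules.

\begin{Theorem}[{\cite[Section 4]{Sa2}, \cite[Section 14.3]{Mo3}}]\label{thm:six}
For $M,N\in D^b\sA(W)$, let $H(M,N)\in D^b\sA(\pt)$ be the direct image of their inner Hom to a point. For $V\in D^b\sA(\pt)$ there is a natural isomorphism
$$\Hom(V\boxtimes M,N)\cong\Hom(V,H(M,N)).$$
If the underlying $\D$-modules are regular, the counit induces an isomorphism $\omega H(M,N)\cong\RHom(\rho M,\rho N)$. If $M$ and $N$ are Hodge modules of weight zero, then $H^i(H(M,N))$ has weights $\ge i$.
\end{Theorem}

In the twistor case we also use the neighbourhood of $\lambda=1$. Take the relative de Rham complex of the underlying family, restrict it as a complex of sheaves to $W\times\{1\}$, and extend scalars from $\C\{t\}$ to $R$. This defines an exact functor $\rho_R$ to complexes of $R$-flat sheaves, which reduces to $\rho$ modulo $t$. By the constructibility theorem of Monteiro Fernandes and Sabbah \cite{MFS}, $\rho_RM$ lies in $D_c(W,R)$. On a point we get a fibre functor $\omega_R$ over $R$, and $\rho_R(V\boxtimes M)=\omega_RV\otimes_R\rho_RM$.

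\subsection{A dg model}\label{se:model}
Let $S=S_1\oplus\dots\oplus S_m\in\sA(W)$ have regular underlying $\D$-module. In the Hodge case, assume that $S$ is pure of weight zero. Choose injective resolutions $S_j\to I_j$ in $\Ind\sA(W)$ and put $I=\bigoplus I_j$. Recall that $D^b\sA(W)$ is the full subcategory of $D(\Ind\sA(W))$ of complexes whose cohomology is bounded and lies in $\sA(W)$ \cite[Theorem 15.3.1]{KS2}.

\begin{Lemma}\label{lem:model}
There is a dg algebra $E$ in $\Ind\sA(\pt)$ acting on $I$, with orthogonal idempotents $e_j:\mathbf 1\to E$ acting as the projections to $I_j$, such that $B=\omega E$ satisfies
$$H^*(B)\xrightarrow{\sim}\Ext^*(\rho S,\rho S).$$
In the Hodge case we can take all weights of $E$ to be non-negative.
\end{Lemma}
\begin{proof}
In the twistor case let $\sT=\MTM(\pt)$. In the Hodge case let $\sT\subset\MHS$ consist of the objects with non-negative weights. This is a Serre subcategory closed under tensor products. Since $\Ext^1$ is right exact on $\MHS$, it is right exact on $\sT$. So higher Ext groups vanish in both categories, and $D^b\sT\to D^b\MHS$ is fully faithful. In both cases Theorem \ref{thm:six} gives $H(S,S)\in D^b\sT$.

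The functor $V\mapsto V\boxtimes I^a$ on $\Ind\sT$ preserves colimits, so it has a right adjoint $\underline{\Hom}(I^a,-)$. Put $E^n=\prod_a\underline{\Hom}(I^a,I^{a+n})$. Then
$$\Hom^\bullet(V,E)=\Hom^\bullet(V\boxtimes I,I)$$
for every complex $V$ in $\Ind\sT$. This universal property gives the algebra structure, the action and the idempotents.

If $V$ is acyclic then so is $V\boxtimes I$, as one sees on underlying $\D$-modules. Hence $E$ is K-injective, and it represents $V\mapsto\Hom(V\boxtimes S,S)$ on the derived category. The counit therefore gives a map $H(S,S)\to E$ which is an isomorphism on $\Hom(V[n],-)$ for all $V\in\sT$ and $n\in\Z$. The objects of $\sT$ generate $\Ind\sT$, so this map is a quasi-isomorphism. Now apply $\omega$ and Theorem \ref{thm:six}.
\end{proof}

For a right dg $B$-module $P$, put $\Psi(P)=P\otimes^L_B\rho I$. By the lemma, $\Psi$ is fully faithful on perfect modules. The same holds over $R$, since Ext groups of algebraically constructible complexes commute with extension of scalars.

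Suppose now that the $\rho S_j$ are the constituents of $K$, listed as in \eqref{eq:cells}. Taking cones one at a time, we get $K\cong\Psi(P)$ for a twisted complex
\begin{equation}\label{eq:P}
P=\Bigl(\bigoplus_{j=1}^m e_jB[n_j],\ d+\delta\Bigr).
\end{equation}
Here $\delta$ is a strictly triangular matrix with entries in $e_iBe_j$, and $(d+\delta)^2=0$.

\section{Hodge structures on rigid complexes}

In this section we prove our first main result.

\begin{Theorem}\label{thm:main}
If $K\in D_c(W)$ is normalized and rigid, then $K\cong\rho M$ for some $M\in D^b\MHM(W)$. If $\End(K)=\C$, then $M$ is unique up to tensoring with a one-dimensional Hodge structure.
\end{Theorem}

\begin{Corollary}\label{cor:ext}
Every $K\in D_c(W)$ with $\Ext^1(K,K)=0$ underlies an object of $D^b\MHM(W)$.
\end{Corollary}
\begin{proof}
By Lemma \ref{lem:trivial}, $K$ is rigid. Let $j$ be an open embedding of $W$ in a smooth projective variety. Then $\Ext^1(j_!K,j_!K)=0$, so $j_!K$ is normalized by Proposition \ref{prop:galois} with $A=\pt$. Hence so is $K$.
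\end{proof}

For example, any local system $L$ with $H^1(W,\mathcal End\,L)=0$, semisimple or not, underlies an admissible complex variation of mixed Hodge structure. This follows from the corollary and the description of smooth mixed Hodge modules in \cite[Theorem 3.27]{Sa2}.

For the rest of this section, $K$ is normalized and rigid.

\subsection{The constituents}\label{se:constituents}

\begin{Proposition}\label{prop:constituents}
Each $L_j$ underlies a polarizable complex variation of Hodge structure.
\end{Proposition}
\begin{proof}
Let $S_j\in\MTM(W)$ be the pure object attached to $\IC(U_j,L_j)$, and take $E$, $I$ and $\delta$ as in section \ref{se:model}.

We begin by constructing a deformation of $K$. Choose a subcomplex of $E$ of finite total length containing the $e_j$ and the entries of $\delta$. Let $E'\subset E$ be the dg subalgebra that it generates. Then $E'$ lies in $\Ind\sT'$ for a finitely generated Tannakian subcategory $\sT'\subset\MTM(\pt)$.

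The tensor isomorphisms $\omega\otimes R\to\omega_R$ on $\sT'$ form a torsor under the Tannakian group of $\sT'$ \cite[Theorem 3.2]{DM}. This group is algebraic, so the torsor is smooth over $R$. The identity modulo $t$ therefore lifts to a tensor isomorphism $\gamma$. It gives an isomorphism of dg algebras $\omega E'\otimes R\cong\omega_RE'$ which fixes the $e_j$. Since $\omega_RE'$ acts on $\rho_RI$, we obtain a complex of $R$-flat sheaves
$$\sK=\Bigl(\bigoplus_j\rho_RI_j[n_j],\ d+\gamma(\delta)\Bigr).$$
It reduces to $K$ modulo $t$, and it is an iterated extension of the $\rho_RS_j[n_j]$. So it is a deformation of $K$.

Next we check that $\sK$ is equisingular. The stalk and costalk Betti numbers of $\rho_RS_j\otimes_R\kk$ are at most those of $\rho S_j$. Hence it satisfies the support conditions of an intersection complex, and it equals $\IC(U_j,L_j')$ with $L_j'=L_{j,R}\otimes_R\kk$. The local system $L_j'$ is irreducible by Burnside's theorem and Nakayama's lemma. By section \ref{se:notation}, these are the constituents of $\sK\otimes_R\kk$.

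Fix $j$ and let $\theta$ be the Higgs field of $L_j$. Since $\det L_j$ has finite order, uniqueness of the harmonic metric gives $\operatorname{tr}\theta=0$. So the determinant of $\nabla_\lambda$ is constant.

For the local monodromies we use Simpson's local correspondence \cite{Si1} on discs transverse to the boundary. A purely imaginary eigenvalue $\alpha$ of a residue of $\theta$ gives a monodromy eigenvalue of absolute value $e^{\pm4\pi|\alpha|}$. By quasi-unipotence, the residues are therefore nilpotent. The conjugacy class of the monodromy is then determined by the parabolic weights and the Jordan types of the residue on the graded pieces. For $|\lambda|=1$, the connection $\nabla_\lambda$ comes from the same holomorphic bundle and metric, with Higgs field $\lambda^{-1}\theta$. So the local conjugacy classes are constant on the unit circle. By analyticity, the local monodromies of $L'_j$ have the same characteristic polynomials and Jordan types as those of $L_j$.

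Thus $\sK$ is equisingular, and hence trivial. Each $L_j'$ is then defined over $\C$, so the traces of its monodromy are constant power series. These are the Taylor series at $\lambda=1$ of the traces of the monodromy of $\nabla_\lambda$. So the character of $\nabla_\lambda$ is independent of $\lambda$. As $L_j$ is irreducible, $\nabla_\lambda\cong\nabla_1$ for all $\lambda$.

We conclude as in \cite[Lemma 4.1]{Si2}. Take $\lambda$ of infinite order with $|\lambda|=1$. The Higgs field $\lambda^{-1}\theta$ has nilpotent residues, so it is purely imaginary. By uniqueness of the metric, the isomorphism $u:\nabla_1\to\nabla_\lambda$ can be scaled to be unitary. Then $u$ commutes with $\nabla^u$, and $u\theta=\lambda^{-1}\theta u$. Since $\lambda$ has infinite order, the eigenbundles of $u$ can be grouped into an orthogonal, $\nabla^u$-parallel $\Z$-grading which $\theta$ lowers by one. This is a polarized variation of Hodge structure.
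\end{proof}

By section \ref{se:hodge}, the constituents of $K$ lift to objects $S_j\in\MHM(W)$ of weight zero. From now on $E$, $B$, $I$ and $P$ refer to these lifts. So $G$ acts on the dg algebra $B$, fixing the $e_j$, and the weights of $B$ are non-negative.

For a commutative $\C$-algebra $A$ and $g\in G(A)$, let $P^g$ be the base change of $P\otimes A$ along the automorphism $g$ of $B\otimes A$. It is obtained by replacing $\delta$ with $g(\delta)$ in \eqref{eq:P}.

\begin{Lemma}\label{lem:fixed}
If $g\in G(R)$ reduces to $1$, there is an isomorphism $P^g\cong P\otimes R$ in $D(B\otimes R)$ which reduces to the identity.
\end{Lemma}
\begin{proof}
The deformation $\Psi(P^g)$ is an iterated extension of the $\IC(U_j,L_j)[n_j]\otimes R$. So it is equisingular, hence trivial. Now use that $\Psi$ is fully faithful over $R$.
\end{proof}

\subsection{The action of the torus}\label{se:torus}
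By a bigraded module we mean a $T$-equivariant dg $B$-module.

\begin{Lemma}\label{lem:torus}
$P$ is quasi-isomorphic to a bigraded module $P'$ which is semi-free on a homogeneous basis and whose weights are bounded below.
\end{Lemma}
\begin{proof}
Let $\tau\in T(\C[T])$ be the tautological point and put $\sP=P^\tau$. If $\delta=\sum_\chi\delta_\chi$ is the decomposition by characters of $T$, then $\tau(\delta)=\sum\delta_\chi\otimes\chi$. Give the function $\chi\in\C[T]$ bidegree $-\chi$. Then $\sP$ is a bigraded $B$-module, semi-free on the elements $e_j\otimes\chi$.

The complex $C=\Hom^\bullet_B(P,\sP)$ is perfect over $\C[T]$, since it has a finite filtration whose quotients are shifts of $e_iBe_j\otimes\C[T]$. Its fibre at $1$ computes $\Ext^*(P,P)$. Apply Lemma \ref{lem:fixed} to the Zariski dense arc $g=(e^t,e^{\sqrt2\,t})$. It shows that the total cohomology of $C$ has the same dimension at the generic point as at $1$. So the minimal free model of $C$ at $1$ has zero differential, and $H^0(C)\to\End(P)$ is onto. In other words, evaluation at $1$ has a section $s:P\to\sP$ up to homotopy.

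The differential of $e_j\otimes\chi$ involves only finitely many basis elements, all with smaller index $j$. Hence the image of $s$ lies in a bigraded submodule $Q\subset\sP$ spanned by finitely many basis elements. So $P$ is a direct summand of $Q$ in $D(B)$.

The algebra $\Gamma=\End_{D(B)}(Q)$ is finite-dimensional and bigraded. Write $1$ as a sum of primitive orthogonal idempotents of $\Gamma^T$. Each of these remains primitive in $\Gamma$, because a finite-dimensional algebra with a $T$-action is local if its invariant subalgebra is local (compare \cite{GG}). Indeed, $T$ acts on the semisimple quotient by inner automorphisms, so it fixes a complete set of primitive idempotents there.

It follows that every idempotent of $\Gamma$ is conjugate to an invariant one. Thus $P$ is the image of an idempotent represented by a chain map $Q\to Q$ of bidegree zero. The mapping telescope of this map is the required $P'$.
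\end{proof}

\subsection{The action of the unipotent radical}\label{se:unipotent}

\begin{Lemma}\label{lem:unipotent}
The bigrading on $P'$ extends to an action of $G$, making $P'$ a dg $E$-module in $\Ind\MHS$.
\end{Lemma}
\begin{proof}
Each generator $z=z_{p,q}$ acts on $B$ by a derivation commuting with the differential. Let $\partial_z$ be the operator on $P'$ which applies $z$ to the coefficients in a homogeneous basis. If $d'$ is the differential of $P'$, then $o_z=[\partial_z,d']$ is a $B$-linear cocycle of cohomological degree one and bidegree $(-p,-q)$.

Put $g=\exp(\epsilon z)\in G(\C[\epsilon]/\epsilon^2)$. The differential of $(P')^g$ is $d'+\epsilon o_z$, so $o_z$ is the class of the extension
$$0\to\epsilon P'\to(P')^g\to P'\to0.$$
This extension splits in $D(B)$, by Lemma \ref{lem:fixed} for $\exp(tz)$ reduced modulo $t^2$. Since $P'$ is semi-free, $o_z=[d',a_z]$ for a $B$-linear map $a_z$ of cohomological degree zero. We may replace $a_z$ by its component of bidegree $(-p,-q)$.

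Let $z$ act on $P'$ by $\partial_z+a_z$. This operator commutes with $d'$, has the correct bidegree, and satisfies the Leibniz rule for the action of $B$. By Theorem \ref{thm:deligne} there are no relations to check. Finally, the weights of $P'$ are bounded below, and only finitely many words in the $z_{p,q}$ lower the weight by a given amount. So each vector is killed by all but finitely many words.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{se:proof}
Let $M=P'\otimes_EI$, a complex in $\Ind\MHM(W)$. The functor $\rho$ is exact and preserves colimits, and $P'$ is semi-free over $B$. Therefore
$$\rho M=P'\otimes_B\rho I\cong\Psi(P)\cong K.$$

In the same way, the underlying complex of $\D$-modules of $M$ is an iterated extension of those of the $S_j[n_j]$. So it has bounded cohomology of finite length. Each $H^i(M)$ is the union of its subobjects in $\MHM(W)$, and the forgetful functor is exact and faithful. Hence $H^i(M)$ lies in $\MHM(W)$ and vanishes for $|i|\gg0$. This shows that $M\in D^b\MHM(W)$.

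For uniqueness, suppose that $\End(K)=\C$ and that $M'$ is another lift. By Theorem \ref{thm:six}, $V=H^0(H(M,M'))$ is one-dimensional. Every object of $D^b\MHS$ is the sum of its shifted cohomology objects, so we get a map $V\boxtimes M\to M'$ whose realization is a nonzero endomorphism of $K$. This map is an isomorphism because $\rho$ is conservative on $D^b\MHM(W)$. \qed

\section{Kernels and their associated graded}

From now on $X$, $Y$ and $Z$ are smooth, connected and projective.

\subsection{Constructible kernels and Hodge kernels}
For $K\in D_c(X\times Y)$ and $K'\in D_c(Y\times Z)$, put
$$K'\circ K=p_{13*}(p_{12}^*K\otimes p_{23}^*K').$$
The unit for this operation is $\C_\Delta$. We call $K$ \textbf{invertible} if there is $K'\in D_c(Y\times X)$ with $K'\circ K\cong\C_\Delta$ and $K\circ K'\cong\C_\Delta$. The same definitions apply to complexes of mixed Hodge modules.

We call a kernel \textbf{non-characteristic} if every nonzero covector $(\xi,\eta)$ in its singular support has both $\xi\ne0$ and $\eta\ne0$. The singular support is closed and conic, so it is then proper over both $T^*X$ and $T^*Y$.

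\subsection{Kernels for $\D_h$-modules}
Let $\D_{W,h}$ be the Rees algebra of $\D_W$. Taking the Rees module of the Hodge filtration gives an exact functor $\fG$ from $\MHM(W)$ to graded $\D_{W,h}$-modules without $h$-torsion. We index the filtration so that the dualizing complex is sent to $\O_{W,h}[d_W]$. Reduction modulo $h$ gives a functor $\gr$ to $\C^\times$-equivariant coherent sheaves on $T^*W$.

We use the following from \cite[Sections 3--5]{CDK}.
\begin{enumerate}
\item For proper $f$, the functor $\fG$ takes $f_*$ to the push-forward $\int_f$. The right adjoint of $\int_f$ is $f^\dagger$, the derived pull-back shifted by the relative dimension.
\item Kernels for $\D_h$-modules compose by $\sQ*\sP=\int_{p_{13}}i^\dagger(\sP\boxtimes\sQ)$, where $i:X\times Y\times Z\to X\times Y\times Y\times Z$ is the diagonal. The unit is $\int_\Delta\O_{X,h}[d_X]$.
\item Let $\iota$ be multiplication by $-1$ on $T^*Y$, and put
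$$\tgr(\sP)=(1\times\iota)^*\gr(\sP)\otimes\omega_Y[-d_X],$$
where $\omega_Y$ is the canonical bundle. Then $\tgr$ takes $*$ to convolution of coherent kernels, and it takes the unit to $\O_\Delta$.
\end{enumerate}

For $M\in D^b\MHM(X\times Y)$ we define
$$\fG^\natural(M)=\fG(M(d_X)[2d_X]),\qquad\cl(M)=\tgr(\fG^\natural(M)).$$
These functors preserve units. An object of $D^b\MHM(X)$ is a kernel from a point to $X$, so $\cl$ applies to it as well.

\subsection{Compatibility with composition}
In general $\fG$ does not commute with pull-back, so $\cl$ need not respect composition. It does so for non-characteristic kernels.

\begin{Lemma}\label{lem:nonchar}
Let $i:W'\to W$ be a closed embedding of smooth varieties and let $M\in D^b\MHM(W)$. If $\SSu(\rho M)$ meets the conormal bundle of $W'$ only in the zero section, then $\fG(i^!M)\cong i^\dagger\fG(M)$.
\end{Lemma}
\begin{proof}
Applying $\fG$ to the counit $i_*i^!M\to M$ and using adjunction gives a natural map $\fG(i^!M)\to i^\dagger\fG(M)$. At $h=1$ it is the usual isomorphism of $\D$-modules. The singular support of a complex is the union of those of its cohomology modules, so we may assume that $M$ is a single module.

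The sheaf $\gr\,\fG(M)$ is Cohen--Macaulay of dimension $d_W$ \cite[5.1.13]{Sa1}. Its support meets $T^*W|_{W'}$ in a set which is finite over an isotropic subset of $T^*W'$, and so has dimension at most $d_{W'}$. Hence local equations for $W'$ form a regular sequence on this sheaf. It follows that $i^\dagger\fG(M)$ is, up to shift, the Rees module of the induced filtration on the restriction of $M$. By Saito's theorem on non-characteristic restriction, this induced filtration is the Hodge filtration of $i^!M$; see \cite[Lemma 2.25]{Sa2} and \cite{Sc}. So the natural map is an isomorphism.
\end{proof}

\begin{Proposition}\label{prop:compose}
Let $M\in D^b\MHM(X\times Y)$ and $N\in D^b\MHM(Y\times Z)$. If either is non-characteristic, then
$$\fG^\natural(N\circ M)\cong\fG^\natural(N)*\fG^\natural(M)\quad\text{and}\quad\cl(N\circ M)\cong\cl(N)*\cl(M).$$
\end{Proposition}
\begin{proof}
We have $N\circ M=p_{13*}i^*(M\boxtimes N)$. The conormal vectors to the diagonal $i$ have the form $(0,\eta,-\eta,0)$, so Lemma \ref{lem:nonchar} applies to $M\boxtimes N$. Moreover, the canonical map
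$$i^*(M\boxtimes N)\to i^!(M\boxtimes N)(d_Y)[2d_Y]$$
is an isomorphism, since this holds on underlying sheaves \cite[Proposition 5.4.13]{KS1}. The first formula now follows from (1) and (2), because $\fG$ commutes with external products. The second follows from (3).
\end{proof}

\section{The associated graded of an equivalence}

We can now prove our second main result.

\begin{Theorem}\label{thm:equiv}
Let $X$ and $Y$ be smooth connected projective varieties.
\begin{enumerate}
\item Let $K\in D_c(X\times Y)$ be invertible. There is a rank one local system $\chi$ on $X$, trivial if $b_1(X)=0$, such that $K\otimes p_1^*\chi$ underlies some $M\in D^b\MHM(X\times Y)$. Given $\chi$, the lift $M$ is unique up to a one-dimensional Hodge structure.
\item Let $M\in D^b\MHM(X\times Y)$ be any object with $\rho M$ invertible. Then $M$, $\fG^\natural(M)$ and $\cl(M)$ are invertible kernels. In particular, $\cl(M)$ induces an equivalence
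$$\Phi:D^b\Coh^{\C^\times}(T^*X)\xrightarrow{\sim}D^b\Coh^{\C^\times}(T^*Y),$$
and also an equivalence of the non-equivariant categories.
\item For such $M$ and every $N\in D^b\MHM(X)$, we have $\cl(M\circ N)\cong\Phi(\cl(N))$.
\end{enumerate}
\end{Theorem}

\subsection{Properties of invertible kernels}
Let $K\in D_c(X\times Y)$ be invertible. For any complex analytic space $S$ of finite dimension, composition with $K$ gives an equivalence $\Theta_S$ from the bounded derived category of all sheaves on $S\times X$ to that on $S\times Y$ \cite[Section 3.6]{KS1}. It commutes with pull-back in $S$ and with tensoring by sheaves on $S$. We have $\Theta_X(\C_\Delta)=K$.

\begin{Lemma}\label{lem:rigid}
There is a rank one local system $\chi$ on $X$, trivial if $b_1(X)=0$, such that $K\otimes p_1^*\chi$ is normalized and rigid. Also $\End(K)=\C$.
\end{Lemma}
\begin{proof}
Applying $\Theta_X$ shows that $p_1^*:H^*(X,\C)\to\Ext^*(K,K)$ is an isomorphism. The restriction of $K$ to $\{x\}\times Y$ is $\Theta_{\pt}(\C_x)\ne0$, so $\Supp K$ maps onto $X$. By Proposition \ref{prop:galois}, we may twist $K$ so that it is normalized. It remains invertible.

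The functor $\Theta_X$ is also an equivalence with coefficients in $R$. By Nakayama's lemma, every deformation of $\C_\Delta$ is a rank one local system on $\Delta$. So every deformation of $K$ has the form $K\otimes p_1^*\psi$ for a character $\psi:\pi_1(X)\to1+tR$.

Suppose that this deformation is equisingular, and take a constituent $\IC(U,L)$ of $K$ with $U$ dominating $X$. Both $L$ and $L\otimes p_1^*\psi$ have determinant of finite order. Since $\pi_1(U)$ has image of finite index in $\pi_1(X)$, the character $\psi$ has finite order. But $1+tR$ is torsion-free, so $\psi$ is trivial.
\end{proof}

\begin{Lemma}\label{lem:ula}
Every invertible kernel is non-characteristic.
\end{Lemma}
\begin{proof}
Let $\xi\in T_x^*X$ be nonzero. Choose a neighbourhood $S$ of $x$ and a holomorphic submersion $f:S\to\C$ with $f(x)=0$ and $df_x=\xi$. Let $i$ be the inclusion of $f^{-1}(0)$, and let $\pi:\widetilde S\to S$ be the pull-back along $f$ of $\exp:\C\to\C$. For a complex $F$ on $S\times X$ or $S\times Y$, the vanishing cycles along $f$ are the cone of $i^*F\to i^*\pi_*\pi^*F$.

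The equivalences $\Theta$ commute with $i^*$ and $\pi^*$. Hence they commute with the right adjoint $\pi_*$, compatibly with the unit. So they commute with vanishing cycles along $f$. These vanish for $\C_\Delta$ because $f$ is a submersion, and therefore they vanish for $K$.

For a constructible complex $F$ and a holomorphic function $g$, the support of the vanishing cycles is exactly the set of points of $g^{-1}(0)$ at which $dg$ lies in $\SSu(F)$ \cite{Ma1,Ma2}. Taking $g=f\circ p_1$, we see that $(\xi,0)\notin\SSu(K)$ at every point $(x,y)$. The transpose of $K$ is also invertible, which gives the other half of the condition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equiv}}
Part (1) follows from Lemma \ref{lem:rigid} and Theorem \ref{thm:main}.

For part (2), apply part (1) to the inverse of $\rho M$. This gives $M'\in D^b\MHM(Y\times X)$ such that $\rho(M\circ M')$ is a rank one local system on the diagonal of $Y\times Y$. So $M\circ M'$ is a rank one variation of Hodge structure on the diagonal. After tensoring $M'$ with the dual variation, we have $M\circ M'\cong\C_\Delta$. By the same argument $M'$ has a right inverse, which must be $M$. Thus $M'$ is a two-sided inverse of $M$.

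By Lemma \ref{lem:ula}, both $M$ and $M'$ are non-characteristic. Proposition \ref{prop:compose} shows that $\fG^\natural(M')$ is inverse to $\fG^\natural(M)$ and that $\cl(M')$ is inverse to $\cl(M)$. These two coherent kernels have supports which are proper over both factors. So they define functors between the bounded coherent derived categories, and these functors are mutually inverse.

Part (3) is Proposition \ref{prop:compose}, with $N$ regarded as a kernel from a point to $X$. \qed

\subsection{Groups of equivalences}

\begin{Corollary}\label{cor:group}
Suppose that $b_1(X)=0$. Sending a kernel $K$ to $\cl(M)$, for any Hodge lift $M$ of $K$, defines an injective homomorphism
$$\{\text{invertible kernels in }D_c(X\times X)\}/\!\cong\ \ \longrightarrow\ \ \{\text{invertible kernels in }D^b\Coh(T^*X\times T^*X)\}/\!\cong.$$
The cohomology sheaves of every kernel in its image are Cohen--Macaulay, with Lagrangian support.
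\end{Corollary}
\begin{proof}
Changing the lift only shifts the $\C^\times$-weight of $\cl(M)$, so the map is well defined. It is a homomorphism by Proposition \ref{prop:compose}. Since $\fG$ is exact and its values have no $h$-torsion, we have $H^i(\gr\,\fG(M))=\gr\,\fG(H^iM)$. This gives the last assertion.

Now suppose that $\cl(M)\cong\O_\Delta$. The same formula shows that $M$ is a single module, placed in the same degree as $\C_\Delta$, whose characteristic cycle is the conormal bundle of the diagonal. Thus $K=\Delta_*\chi$ for a rank one local system $\chi$, and $\cl(M)$ is $\O_\Delta$ twisted by the line bundle $\chi\otimes\O_X$. This line bundle is therefore trivial. Since $b_1(X)=0$, the character $\chi$ has finite order. A unitary character whose line bundle is trivial is itself trivial, so $K\cong\C_\Delta$.
\end{proof}

\end{document}
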